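\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}_n}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\mm}{\mathbf{m}}
\newcommand{\bR}{\mathbf{R}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Uniform Weyl bounds]{Uniform Weyl bounds for Rankin--Selberg convolutions of every degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ and $G$ be Siegel cusp forms of degree $n$. We prove that their
Rankin--Selberg convolution satisfies the Weyl bound
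$$
D\left(\tfrac{n+1}{4}+it,F\otimes G\right)\ll |t|^{n(n+1)/3+\eps}
$$
on its critical line. This follows from a Lindel\"of-on-average estimate for the
triple products of $F$ and $G$ with Maass forms and Eisenstein series, in spectral
boxes with sides $t_1^{1/3},\dots,t_n^{1/3}$. The estimate holds for every lattice in
$\mathrm{Sp}_{2n}(\R)$ and is uniform in all the spectral parameters $t_j$.
\end{abstract}

\maketitle

\section{Introduction}

A basic problem about Rankin--Selberg $L$-functions is to find bounds that are both
strong and uniform in the archimedean parameters. Let $f$ be a Maass cusp form for
$\mathrm{SL}_2(\Z)$ with spectral parameter $\mu_f$, and fix a cusp form $g$. Convexity
gives $L(1/2+it,f\otimes g)\ll(\mu_f+|t|)^{1+\eps}$. Jutila and Motohashi \cite{JM}
lowered the exponent to $2/3$ for $|t|\le\mu_f^{2/3}$, and Sun \cite{Sun} obtained $9/10$
for all $t$ and $\mu_f$. The benchmark is the Weyl exponent, two thirds of the convexity
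exponent. Blomer, Jana and Nelson \cite{BJN} reached it in the $t$-aspect, improving on
Bernstein and Reznikov \cite{BR2}. Wang \cite{Wa} reached it at $t=0$ with $f$ and $g$ both
varying in the generic range, and Adve et al.\ \cite{Ad} reached it for trilinear periods
of holomorphic forms on compact hyperbolic surfaces. These three results come from mean
values over spectral windows $[T,T+T^{1/3+\eps}]$.

All of this concerns $\mathrm{GL}_2$. In higher rank, Kr\"otz and Stanton \cite{KS} proved
exponential decay of triple products, and Nelson \cite{Ne} proved subconvex bounds with
small savings for unitary groups. We know of no bound of Weyl strength there. In this
paper we prove one for $\mathrm{Sp}_{2n}$, for every $n$.

Let $F$ and $G$ be holomorphic cusp forms of weight $k$ for $\mathrm{Sp}_{2n}(\Z)$, with
Fourier coefficients $a_F(S)$ and $a_G(S)$. Let $f$ be a constant or a Maass cusp form for
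$\mathrm{GL}_n(\Z)$, of $L^2$-norm one, viewed as a function of degree $0$ on positive
definite matrices. The Rankin--Selberg convolution twisted by $f$ is
$$
D(s,F\otimes G,f)=\sum_{S}\frac{a_F(S)\overline{a_G(S)}f(S^{-1})}
{\#\mathrm{Aut}(S)\,(\det S)^{s+k-(n+1)/2}},
$$
where $S$ runs over the classes of positive definite half-integral matrices. We omit $f$
when it is constant. The series continues meromorphically, and its critical line is
$\re s=(n+1)/4$. The convexity bound on this line is $|t|^{n(n+1)/2+\eps}$. This is what a
sharp mean value over a dyadic spectral box gives. For odd $n$ it is also the
Phragm\'en--Lindel\"of bound, which for even $n$ is slightly weaker.

\begin{theorem}\label{thm:weyl}
For every $n\ge1$ and $|t|\ge1$ we have
$$
D\left(\tfrac{n+1}{4}+it,F\otimes G\right)\ll_{F,G,\eps}|t|^{n(n+1)/3+\eps}.
$$
\end{theorem}

Our second result is uniform in $t$ and in the spectral parameter
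$\mu=(\mu_1,\dots,\mu_n)$ of $f$, normalized as in Section \ref{sec:RS}. For
$T_1\ge\dots\ge T_n\ge1$ put
\begin{equation}\label{eq:P}
\mathcal P(T_1,\dots,T_n)=\prod_{1\le p\le q\le n}T_p\left(T_p-T_q+T_p^{1/3}\right).
\end{equation}

\begin{theorem}\label{thm:uniform}
Let $T\in\R$, and let $T_1\ge\dots\ge T_n$ be the numbers $1+|T+\im\mu_j|$. Then
$$
\int_{|t-T|\le T_n^{1/3}}\left|D\left(\tfrac{n+1}{4}+it,F\otimes G,f\right)\right|^2\dd t
\ll_{F,G,\eps}T_1^{\eps}\,\mathcal P(T_1,\dots,T_n).
$$
\end{theorem}

The convexity bound for this integral is $T_1^\eps\prod_{p\le q}T_p^2$. We therefore save
at least $(T_1\cdots T_n)^{2/3}$ in every range, even when some of the $T_j$ stay bounded.
For $n=2$, $f$ is an even Maass form for $\mathrm{SL}_2(\Z)$ and
$T_{1,2}=1+\big||T|\pm\mu_f/2\big|$. The bound is then $O((\mu_f+|T|)^{14/3+\eps})$ for all
$T$ and $\mu_f$, where convexity gives the exponent $6$.

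Both theorems follow from a statement about the whole spectrum, which needs no arithmetic.
Let $\Gamma$ be any lattice in $\mathrm{Sp}_{2n}(\R)$. Let $F$ and $G$ be holomorphic
forms of integral weight $k$ for $\Gamma$ such that $(\det y)^{k/2}F$ and $(\det y)^{k/2}G$
are bounded. Let $\mathfrak m$ be the spectral measure of
$\Phi=(\det y)^kF\overline G$ (see Section \ref{sec:spherical}). It gives mass
$|\langle\Phi,\phi\rangle|^2$ to each member $\phi$ of an orthonormal family of Maass
forms, and it includes the continuous spectrum. Write $t_1\ge\dots\ge t_n\ge0$ for the
imaginary parts of a spectral parameter.

\begin{theorem}\label{thm:main}
Let $T_1\ge\dots\ge T_n\ge1$, and let $\mathcal B$ be the set of spectral parameters,
tempered or not, with $|t_j-T_j|\le2T_j^{1/3}$ for all $j$. Then
$$
\int_{\mathcal B}e^{\pi(t_1+\dots+t_n)}\,\dd\mathfrak m
\ll_{\Gamma,F,G,\eps}T_1^{\eps}\,(T_1\cdots T_n)^{2k-n-1}\,\mathcal P(T_1,\dots,T_n).
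$$
\end{theorem}

The quantity $\prod_jT_j^{2k-n-1}e^{-\pi t_j}$ is the size of the squared gamma factor in
the Rankin--Selberg integral, and $\mathcal P$ is the order of the Plancherel measure of
$\mathcal B$. So this is the Lindel\"of bound on average over $\mathcal B$.

For $n=1$ we obtain a new proof of the bounds of \cite{BJN} and \cite{Ad} for holomorphic
forms of equal weight; we do not improve their exponent. The new cases are $n\ge2$, where
$D(s,F\otimes G,f)$ in general has no Euler product.

Estimating triple products by analytic continuation goes back to Good \cite{Go}, Sarnak
\cite{Sa} and Bernstein--Reznikov \cite{BR1}, and to \cite{KS} in higher rank. Our choice
of test vectors is guided by the orbit method of Nelson and Venkatesh \cite{NV}. The main
new ingredient is square-root cancellation in $L^4$ for twisted horospherical integrals
(Lemma \ref{lem:L4general}). Such integrals were bounded pointwise in rank one in
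\cite{Ve} and \cite{FFT}. We prove the $L^4$ bound by running the biorthogonality argument
of Fefferman and C\'ordoba \cite{Fe,Co} on the group. An $L^4$ bound of another kind, due
to Ki \cite{Ki}, was applied to Rankin--Selberg subconvexity by Xu \cite{Xu}.

\medskip
Section \ref{sec:outline} sketches the argument and Section \ref{sec:prelim} collects the
tools. The theorems are proved in Section \ref{sec:proof}, apart from two estimates for
integrals that occupy Section \ref{sec:integrals}.

\bigskip
\noindent{\bf Notation.}
Implied constants may depend on $\Gamma,F,G$ and on $\eps>0$, whose value may change from
line to line. Scalars are identified with scalar matrices. For a matrix $M$, $\|M\|$ is
the operator norm, $\sigma_1(M)\ge\sigma_2(M)\ge\cdots$ are the singular values, and
$M^{[l]}$ is the upper left $l\times l$ block. We write $V$ for the real symmetric
$n\times n$ matrices and $V^+$ for the positive definite ones. The symmetric $l\times l$
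matrices form the space $V_l$, which we embed in $V$ as the upper left block. Gradients
are taken with respect to the trace pairing.

\section{Outline of the proof}\label{sec:outline}

For this sketch let all $T_j$ equal $T$, and put $N=n(n+1)/2$. The right translates of
$\Phi$ continue analytically to products $(F|g)(z_1)\overline{(G|g)(z_2)}$ with
independent points $z_1,z_2$, and Bessel's inequality continues with them. We take $z_1$
near $0$ and $z_2$ near $\infty$, at distance $1/T$ from the boundary, and integrate each
point against an additive character. Up to translation and a factor $T^{nk}$, this gives
$F_\xi\overline{G_\eta}$, where
$$
F_\xi(g)=\int_{u\in V,\ \|u\|\le R}(F|g)(u+i)e^{-i\tr\xi u}\,\dd u
$$
and $\xi,\eta$ are close to $1$.

On the spectral side we obtain the Fourier transform of an explicit kernel in two matrix
variables $u,v$. An exact identity shows that its local frequencies $(\xi,\eta)$ satisfy
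$$
\sigma_j\left(\xi^{1/2}(T-uv/T)\eta^{1/2}\right)=t_j .
$$
Frequencies are defined only up to $O(1/R)$. Hence the Fourier transform is concentrated
where
$$
T\sigma_j(\xi^{1/2}\eta^{1/2})=t_j+O\left(T/R+R^2/T\right).
$$
We choose $R=T^{2/3}$. The relevant pairs $(\xi,\eta)$ then fill a set of volume $R^{-N}$,
and Plancherel's formula gives
$$
R^{2N}\int_{\mathcal B}e^{\pi(t_1+\dots+t_n)}\dd\mathfrak m
\ll R^{-N}T^{2nk}\max_{\xi,\eta}\|F_\xi\|_4^2\|G_\eta\|_4^2 .
$$
Theorem \ref{thm:main} follows if $\|F_\xi\|_4\ll R^{N/2+\eps}$.

To prove this for $\xi=1$, cut the range of $u$ into $Z^N$ cubes. Translating $g$ by a
small group element preserves the $L^4$-norm and multiplies the integrand by a phase
$e^{i\tr(\alpha u+\beta u^2)}$. After averaging over $\alpha$ and $\beta$, the only
quadruples of cubes that contribute to the fourth moment lie near the variety
$$
u_1+u_2=u_3+u_4,\qquad u_1^2+u_2^2=u_3^2+u_4^2 .
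$$
For real symmetric matrices this variety has dimension $2N$, the same as its diagonal
part. So passing from $R/Z$ to $R$ costs only $Z^{N/2}$, and we iterate.

\section{Preliminaries}\label{sec:prelim}

\subsection{Siegel cusp forms}
The group $\mathcal G=\mathrm{Sp}_{2n}(\R)$ acts on $\HH=V+iV^+$. Let $K$ be the
stabilizer of $i$ and let $X=\Gamma\backslash\mathcal G$. For
$g=\left(\begin{smallmatrix}A&B\\C&D\end{smallmatrix}\right)$ put $j(g,z)=\det(Cz+D)$ and
$(F|g)(z)=j(g,z)^{-k}F(gz)$. We use the elements
$$
\mathbf n(x)=\begin{pmatrix}1&x\\0&1\end{pmatrix},\quad
\mm(h)=\begin{pmatrix}h&0\\0&h^{-\top}\end{pmatrix},\quad
J=\begin{pmatrix}0&-1\\1&0\end{pmatrix},\quad
g_0=\frac1{\sqrt2}\begin{pmatrix}1&1\\-1&1\end{pmatrix}.
$$
For fixed $z$, $g\mapsto(F|g)(z)$ is a function on $X$. Uniformly in $g$ and $x$,
\begin{equation}\label{eq:bounded}
(F|g)(x+iy)\ll(\det y)^{-k/2}.
\end{equation}
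The same holds for $G$.

\subsection{Spherical functions}\label{sec:spherical}
For background see \cite[Ch.~IV]{He1}. Write $y\in V^+$ as
$U\diag(d_1(y),\dots,d_n(y))U^\top$ with $U$ upper unitriangular. Each $d_j$ is a quotient
of consecutive lower right principal minors. Put
$$
p_s(y)=\prod_jd_j(y)^{s_j}\quad(s\in\C^n),\qquad
\rho=\left(\tfrac n2,\tfrac{n-1}2,\dots,\tfrac12\right).
$$
If $y$ is complex symmetric with $\re y\in V^+$, then $\re d_j(y)>0$, because $1/d_j(y)$
is a diagonal entry of the inverse of a principal submatrix. So $p_s$ extends
holomorphically to such $y$ by principal branches.

The spherical functions are $\varphi_\nu(g)=\int_Kp_{\rho+\nu}(\im(\kappa gi))\,\dd\kappa$
with $\nu\in\C^n$. The function $\varphi_\nu$ determines $\nu$ up to signed permutations.
If $\varphi_\nu$ is positive definite, then $\re\nu\ll1$ and
$\varphi_\nu=\varphi_{-\bar\nu}$. The positive roots are $e_p\pm e_q$ $(p<q)$ and $2e_p$.
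We always choose the representative $\nu$ for which $(t_1,\dots,t_n)=\im\nu$ satisfies
$t_1\ge\dots\ge t_n\ge0$ and
\begin{equation}\label{eq:rep}
\langle\re\nu,\alpha\rangle\le0\quad\text{for all positive roots $\alpha$ orthogonal to }\im\nu.
\end{equation}

For $z=g_zi\in\HH$ define $\Phi_z\in L^2(X)$ by $\Phi_z(g)=\Phi(gz)$. By the
Bochner--Godement theorem \cite[Ch.~9]{Wo}, there is a unique finite positive measure
$\mathfrak m$ on the parameters of positive definite spherical functions such that
\begin{equation}\label{eq:bochner}
\langle\Phi_z,\Phi_{z'}\rangle=\int\varphi_\nu(g_{z'}^{-1}g_z)\,\dd\mathfrak m(\nu).
\end{equation}
This is the spectral measure of $\Phi$. The next lemma is an identity for tempered $\nu$.
It lets us treat non-tempered parameters in the same way.

\begin{lemma}\label{lem:contraction}
Let $\varphi_\nu$ be positive definite. For finitely many $c_l\in\C$ and $z_l\in\HH$,
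$$
\int_K\Big|\sum_lc_l\,p_{\rho+\nu}(\im(\kappa z_l))\Big|^2\dd\kappa
\le\sum_{l,l'}c_l\overline{c_{l'}}\,\varphi_\nu(g_{z_{l'}}^{-1}g_{z_l}).
$$
\end{lemma}

\begin{proof}
Let $\mathcal G_0$ be the Borel subgroup of all $\mathbf n(x)\mm(h)$ with $h$ upper
triangular. Let $\pi_\nu$ be the spherical principal series, realized on
$L^2((K\cap\mathcal G_0)\backslash K)$, so that
$(\pi_\nu(g_z)1)(\kappa)=p_{\rho+\nu}(\im(\kappa z))$. Put $\nu'=-\bar\nu$. The $L^2$ inner
product pairs $\pi_\nu$ invariantly with $\pi_{\nu'}$.

We have $\nu=w\nu'$ for a Weyl element $w$. It fixes the dominant vector $\im\nu$, so a
reduced word for $w$ contains only simple reflections that fix $\im\nu$. Let
$\mathcal A:\pi_{\nu'}\to\pi_\nu$ be the standard intertwining operator, normalized by
$\mathcal A1=1$. It is a product of rank one operators \cite[Ch.~VII]{Kn}. Each of these
acts along the circle fibres of the flag manifold, and multiplies the $m$-th Fourier mode by
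$$
\pm\prod_{j=1}^{|m|}\frac{2j-1-\lambda}{2j-1+\lambda},\qquad
\lambda=2\langle\nu',\alpha^\vee\rangle,
$$
where $\alpha$ is a positive root orthogonal to $\im\nu$. By \eqref{eq:rep} we have
$\lambda\ge0$, so $\|\mathcal A\|\le1$.

For $\phi=\sum c_l\pi_{\nu'}(g_{z_l})1$, the two sides of the lemma are
$\|\mathcal A\phi\|^2$ and $\langle\mathcal A\phi,\phi\rangle$, and the latter is
non-negative. By a theorem of Kostant and Helgason \cite{Ko,He2}, the vector $1$ is cyclic
in $\pi_{\nu'}$ unless $2\langle\nu',\alpha^\vee\rangle$ is a negative odd integer for some
positive root $\alpha$. Here each of these numbers is non-real or non-negative. So the
vectors $\phi$ are dense. Hence $0\le\mathcal A\le1$ and $\mathcal A^2\le\mathcal A$.
\end{proof}

\subsection{Rankin--Selberg convolutions}\label{sec:RS}
Let $\Gamma=\mathrm{Sp}_{2n}(\Z)$. The parameter $\mu$ of $f$ is defined by requiring
$f(y)(\det y)^{(n+1)/4}$ to have the same eigenvalues as $p_{\rho+\mu}$ under the invariant
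differential operators on $V^+$. Then $\re\mu\ll1$, and $-\bar\mu$ is a permutation of
$\mu$. For constant $f$, $\mu$ is real. Let $\Gamma_\infty$ be the Siegel parabolic
subgroup of $\Gamma$ and put
$$
E(z,s,f)=\sum_{\gamma\in\Gamma_\infty\backslash\Gamma}f(\im\gamma z)(\det\im\gamma z)^s .
$$
Unfolding and Maass's gamma integral \cite[\S\S6--7]{Ma} give
\begin{equation}\label{eq:unfold}
\int_{\Gamma\backslash\HH}\Phi\,E(\cdot,s,f)
=c_{n,k}(4\pi)^{-ns}\prod_{j=1}^n\Gamma\left(s+\mu_j+k-\tfrac{3n+1}4\right)D(s,F\otimes G,f)
\end{equation}
with $c_{n,k}>0$. For $s=(n+1)/4+it$ the Eisenstein series has spectral parameter
$(\mu_j+it)_j$. It occurs in Langlands' Plancherel formula \cite{La} with measure
$c_n\,\dd t$, where $c_n>0$. This includes constant $f$, which lies in the discrete
spectrum of the Levi subgroup.

For constant $f$, multiply \eqref{eq:unfold} by
$\zeta^*(2s)\prod_{1\le j\le n/2}\zeta^*(4s-2j)$, where $\zeta^*$ is the completed zeta
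function. The product is invariant under $s\mapsto(n+1)/2-s$ and has finitely many poles,
all real \cite{Ka,BoR}. It has finite order, by the corresponding bound for Eisenstein
series \cite{Mu}. By the Phragm\'en--Lindel\"of principle,
$$
L(s)=\zeta(2s)\prod_{1\le j\le n/2}\zeta(4s-2j)\cdot D(s,F\otimes G)
$$
therefore grows polynomially in vertical strips.

\subsection{A counting lemma}
For $x_1,\dots,x_4\in V_l$ put
$$
Q(x_1,\dots,x_4)=\left(x_1+x_2-x_3-x_4,\ x_1^2+x_2^2-x_3^2-x_4^2\right).
$$

\begin{lemma}\label{lem:count}
There is $\theta=\theta(n)\in(0,1]$ with the following property. For $l\le n$ and
$C,Z\ge1$, the set of $(x_1,\dots,x_4)\in V_l^4$ with $\|x_j\|\le C$ and
$\|Q\|\le CZ^{-1/\theta}$ can be covered by $O_C(Z^{l(l+1)})$ balls of radius $1/Z$.
\end{lemma}

\begin{proof}
The zero set of $Q$ is a cone. By \L ojasiewicz's inequality \cite[\S2.6]{BCR} and
scaling, there is $\theta>0$ such that the distance to it is $O_C(\|Q\|^\theta)$ when
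$\|x_j\|\le C$. A bounded semialgebraic set of dimension $d$ can be covered by $O(Z^d)$
balls of radius $1/Z$ \cite[Ch.~5]{YC}. So it suffices to show that $\{Q=0\}$ has
dimension at most $l(l+1)$.

Write $x_3=x_1+a$ and $x_4=x_1+b$. Then $Q=0$ means that $x_2=x_1+a+b$ and $ab+ba=0$. We
must show that the anticommuting pairs form a set of dimension at most $l(l+1)/2$.

Stratify by the multiplicities of the eigenvalues of $a$. Let $0$ have multiplicity $m_0$,
and let the distinct non-zero pairs $\pm\lambda_j$ have multiplicities $m_j^\pm$, with
$m_j^++m_j^-\ge1$. These matrices $a$ form a set of dimension
$$
\binom l2-\binom{m_0}2+\sum_j\left(1-\binom{m_j^+}2-\binom{m_j^-}2\right).
$$
The matrices $b$ that anticommute with a given $a$ form a space of dimension
$\binom{m_0+1}2+\sum_jm_j^+m_j^-$. The total is
$$
\binom l2+m_0+\sum_j\left(1+\frac{m_j^++m_j^-}2-\frac{(m_j^+-m_j^-)^2}2\right).
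$$
The $j$-th summand is at most $m_j^++m_j^-$, both when this number is $1$ and when it is
at least $2$. So the total is at most $\binom l2+l$.
\end{proof}

\section{Proof of the main theorems}\label{sec:proof}

\subsection{Reduction}
We first deduce Theorems \ref{thm:uniform} and \ref{thm:weyl} from Theorem \ref{thm:main}.

If $|t-T|\le T_n^{1/3}$, the parameter $(\mu_j+it)_j$ belongs to $\mathcal B$. The real
parts of the $\mu_j$ with a given imaginary part sum to zero. Stirling's formula thus gives
$$
\prod_j\left|\Gamma\left(k-\tfrac n2+\mu_j+it\right)\right|^{-2}
\ll e^{\pi(t_1+\dots+t_n)}(T_1\cdots T_n)^{-(2k-n-1)}.
$$
Theorem \ref{thm:uniform} follows from \eqref{eq:unfold} on discarding the rest of the
spectrum.

Let $s_0=(n+1)/4$ and let $|t|$ be large. On the line $\re s=s_0$ the zeta factors in
$L(s)$ have arguments of real part at least $1$. So they and their reciprocals are
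$O(|t|^\eps)$. For $s=s_0+1/\log|t|+it'$ with $|t'|\asymp|t|$, apply Cauchy's formula to
$L(w)e^{(w-s)^2}$ on the rectangle $s_0\le\re w\le n+2$, $|\im(w-s)|\le\log|t|$. The
horizontal sides are negligible by polynomial growth. Theorem \ref{thm:uniform} gives
$$
L(s)\ll1+\log|t|\int_{|t''-t'|\le\log|t|}|L(s_0+it'')|\,\dd t''\ll|t|^{n(n+1)/3+\eps}.
$$
The functional equation gives the same bound for $\re s=s_0-1/\log|t|$. The maximum
principle for $L(w)e^{(w-s_0-it)^2}$ between these two lines proves Theorem \ref{thm:weyl}.

We turn to Theorem \ref{thm:main}. Let $\delta_0>0$ be a small constant and $C_0$ a large
one, both depending only on $n$ and $k$. Put
$$
\tau_j=\max(T_j,C_0),\qquad\tau=\diag(\tau_1,\dots,\tau_n),\qquad r=\#\{j:T_j\ge C_0\}.
$$
Since $\mathfrak m$ is finite, we may assume $r\ge1$. For $\nu\in\mathcal B$ we have
\begin{equation}\label{eq:tj}
0\le t_j\le3\tau_j\quad(j\le n),\qquad|t_j-\tau_j|\le2\tau_j^{1/3}\quad(j\le r).
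\end{equation}

\subsection{Analytic continuation of Bessel's inequality}
Let $\mathcal U$ be the set of real $n\times n$ matrices $h$ with
$$
|(h-1)_{pq}|\le\delta_0\min(\tau_p/\tau_q,\tau_q/\tau_p)^{1/2}\quad\text{for all }p,q.
$$
Then
\begin{equation}\label{eq:volU}
\vol\mathcal U\asymp\prod_{p<q}\tau_q/\tau_p .
\end{equation}
For $a,b\in\HH$ define
\begin{equation}\label{eq:W}
W(a,b)=(1-a)^{-1}+(1-b)^{-1}-1=(1-a)^{-1}(1-ab)(1-b)^{-1}
\end{equation}
and $W_h(a,b)=W(hah^\top,h^{-\top}bh^{-1})$. These matrices lie in $\HH$, so
$p_s(-iW_h(a,b))$ is holomorphic on $\HH^2$.

\begin{lemma}\label{lem:bessel}
For every compactly supported complex measure $\omega$ on $\HH^2$,
$$
\int_{\mathcal B}\int_{\mathcal U}\left|\int\frac{p_{\rho+\nu}(-iW_h(a,b))}{\det(1-ab)^k}
\,\dd\omega\right|^2\dd h\,\dd\mathfrak m(\nu)
\ll\int_X\left|\int(F|g)(a)\overline{(G|gJ)(-\bar b)}\,\dd\omega\right|^2\dd g .
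$$
\end{lemma}

\begin{proof}
The element $g_0\mm(h)g_0^{-1}$ lies in $\mathcal G_0$ only if $h$ is orthogonal and upper
triangular, which leaves finitely many $h$. The flag manifold has dimension $n^2$. So
$h\mapsto\mathcal G_0g_0\mm(h)$ is a chart of $\mathcal G_0\backslash\mathcal G$ near
$h=1$. Since $\re\nu$ is bounded, Lemma \ref{lem:contraction} and \eqref{eq:bochner} give,
for small $\delta_0$,
$$
\int_{\mathcal B}\int_{\mathcal U}\Big|\sum_lc_l\,p_{\rho+\nu}(\im(g_0\mm(h)z_l))\Big|^2
\dd h\,\dd\mathfrak m(\nu)\ll\Big\|\sum_lc_l\Phi_{z_l}\Big\|_2^2 .
$$
Hence there is an operator $\mathcal T:L^2(X)\to L^2(\mathcal B\times\mathcal U)$ of norm
$O(1)$ such that $(\mathcal T\Phi_z)(\nu,h)=p_{\rho+\nu}(\im(g_0\mm(h)z))$ for all $z$.

Put
$$
\Phi_{a,b}(g)=\det\left(\frac{1-ab}{2i}\right)^k(F|g)(a)\overline{(G|gJ)(-\bar b)} .
$$
By \eqref{eq:bounded}, this is a holomorphic function of $(a,b)\in\HH^2$ with values in
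$L^2(X)$. We claim that
\begin{equation}\label{eq:T}
(\mathcal T\Phi_{a,b})(\nu,h)=p_{\rho+\nu}(-iW_h(a,b)).
\end{equation}
The right side is holomorphic with values in $L^2(\mathcal B\times\mathcal U)$, because it
is pointwise holomorphic and locally uniformly bounded. If $b=\bar a^{-1}$, then
$\Phi_{a,b}=\Phi_a$, and the formula $g_0z=2(1-z)^{-1}-1$ gives
$-iW_h(a,b)=\im(g_0\mm(h)a)$. So \eqref{eq:T} holds on a maximal totally real submanifold,
and therefore everywhere.

The determinant of $1-ab=(b^{-1}-a)b$ does not vanish on $\HH^2$. Divide \eqref{eq:T} by
its $k$-th power and integrate against $\omega$.
\end{proof}

\subsection{Choosing the test vectors}
Put
$$
R_{pq}=\min(\tau_p,\tau_q)^{2/3},\qquad\mathcal V=\prod_{p\le q\le r}R_{pq}.
$$
Fix a non-zero, real, even, smooth function $\psi_0$ supported in $[-1,1]$. For $u\in V_r$
let $\psi(u)=\prod_{p\le q\le r}\psi_0(u_{pq}/R_{pq})$. Given $\xi,\eta\in V_r$, we take
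for $\omega$ the image of the measure
$\psi(u)\psi(v)e^{-i\tr(\xi u+\eta v)}\,\dd u\,\dd v$ on $V_r^2$ under
$$
a=\tau^{-1/2}(u+i)\tau^{-1/2},\qquad b=\tau^{-1/2}(v+i)\tau^{-1/2}.
$$
Let $\mathcal K_{\nu,h}(\xi,\eta)$ be the inner integral on the left of Lemma
\ref{lem:bessel}. The inner integral on the right factors as
$$
(\det\tau)^kF_\xi\big(g\mm(\tau^{-1/2})\big)\overline{G_\eta\big(gJ\mm(\tau^{-1/2})\big)},
$$
where
$$
F_\xi(g)=\int_{V_r}(F|g)(u+i)\psi(u)e^{-i\tr\xi u}\,\dd u
$$
and $G_\eta$ is defined likewise. The Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:CS}
\int_{\mathcal B}\int_{\mathcal U}|\mathcal K_{\nu,h}(\xi,\eta)|^2\,\dd h\,\dd\mathfrak m(\nu)
\ll(\det\tau)^{2k}\|F_\xi\|_4^2\|G_\eta\|_4^2 .
\end{equation}
The next two lemmas are proved in Section \ref{sec:integrals}.

\begin{lemma}\label{lem:L4}
If $\|\xi-1\|\le1/2$, then $\|F_\xi\|_4$ and $\|G_\xi\|_4$ are
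$O(\tau_1^\eps\mathcal V^{1/2})$.
\end{lemma}

For a constant $C_1$, let $\mathcal R$ be the set of $(\xi,\eta)\in V_r^2$ with
$\|\xi-1\|,\|\eta-1\|\le1/2$ and
$$
\left|\sigma_j\big(\xi^{1/2}\tau^{[r]}\eta^{1/2}\big)-\tau_j\right|\le C_1\tau_j^{1/3}
\qquad(1\le j\le r).
$$

\begin{lemma}\label{lem:kernel}
The constants $\delta_0,C_0,C_1$ can be chosen so that, for all $\nu\in\mathcal B$ and
$h\in\mathcal U$,
$$
\int_{\mathcal R}|\mathcal K_{\nu,h}(\xi,\eta)|^2\,\dd\xi\,\dd\eta
\gg e^{\pi(t_1+\dots+t_n)}\mathcal V^2 .
$$
\end{lemma}

\subsection{The volume of the set of frequencies}

\begin{lemma}\label{lem:volume}
We have
$\displaystyle\vol\mathcal R\ll\prod_{p\le q\le n}\frac{\tau_p-\tau_q+\tau_p^{1/3}}{\tau_p}$.
\end{lemma}

\begin{proof}
The factors with $q>r$ are $\asymp1$, so we may assume $r=n$. Fix $\eta=B^\top B$ with $B$
upper triangular, and put $Y=B\tau\xi\tau B^\top$. Then
$\dd\xi\asymp(\det\tau)^{-n-1}\dd Y$ and $Y_{qq}\ll\tau_q^2$. Write
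$Y=o\diag(\sigma_j^2)o^\top$ with $o\in\mathrm O(n)$ and
$\sigma_j=\sigma_j(\xi^{1/2}\tau\eta^{1/2})\asymp\tau_j$. In these coordinates $\dd Y$ is a
constant multiple of $\prod_{p<q}|\sigma_p^2-\sigma_q^2|\prod_j\dd(\sigma_j^2)\,\dd o$.

The bound for $Y_{qq}$ forces $o_{qp}\ll\tau_q/\tau_p$, that is, $\tau^{-1}o\tau\ll1$. The
set of such $o$ has Haar measure $O(\prod_{p<q}\tau_q/\tau_p)$. To see this, let $U$ run
over a fixed small neighbourhood of $1$ in the upper triangular matrices. The products
$oU$ fill a set of comparable Lebesgue measure. Since $\tau^{-1}U\tau\ll1$, they satisfy
$(oU)_{qp}\ll\min(1,\tau_q/\tau_p)$, which gives the claim. Therefore
$$
\vol\mathcal R\ll(\det\tau)^{-n-1}\prod_j\tau_j^{4/3}
\prod_{p<q}\tau_q\left(\tau_p-\tau_q+\tau_p^{1/3}\right).
$$
This is the stated bound, because $(\det\tau)^{n+1}=\prod_{p\le q}\tau_p\tau_q$.
\end{proof}

\subsection{Conclusion}
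Integrate \eqref{eq:CS} over $\mathcal R$ and apply Lemmas \ref{lem:L4} and
\ref{lem:kernel}. The factors $\mathcal V^2$ cancel. By \eqref{eq:volU} and Lemma
\ref{lem:volume},
$$
\int_{\mathcal B}e^{\pi(t_1+\dots+t_n)}\dd\mathfrak m
\ll\tau_1^\eps(\det\tau)^{2k}\frac{\vol\mathcal R}{\vol\mathcal U}
\ll\tau_1^\eps(\det\tau)^{2k-n-1}\mathcal P(\tau_1,\dots,\tau_n).
$$
Here we used $(\det\tau)^{n+1}\prod_{p<q}\tau_p/\tau_q=\prod_{p\le q}\tau_p^2$. Since
$\tau_j=T_j+O(1)$, Theorem \ref{thm:main} follows.

\section{Estimation of integrals}\label{sec:integrals}

We begin with a more flexible form of Lemma \ref{lem:L4}. Let $\bR=(R_1,\dots,R_n)$ with
$R_1\ge\dots\ge R_n\ge1$. Write $\bR_{pq}=\min(R_p,R_q)$ and
$|\bR|=\prod_{p\le q}\bR_{pq}$, and let $x/\bR$ be the matrix $(x_{pq}/\bR_{pq})$. For
$\Psi\in C_c^\infty(V\times V^+)$ define a function on $X$ by
$$
I[\bR,\Psi](g)=\int_{V^+}\int_V(F|g)(x+iy)\Psi(x/\bR,y)e^{-i\tr x}\,\dd x\,\dd y .
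$$
We call a family of functions $\Psi$ \emph{bounded} if its members have a common compact
support and each derivative is uniformly bounded.

\begin{lemma}\label{lem:L4general}
For $\Psi$ in a bounded family, $\|I[\bR,\Psi]\|_4\ll R_1^\eps|\bR|^{1/2}$.
\end{lemma}

\begin{proof}
Let $\theta$ be as in Lemma \ref{lem:count}, and fix $0<\delta\le\theta/8$. Put $R=R_1$,
$Z=R^\delta$ and $R_j'=\min(R_j,R/Z)$. Take a smooth partition of unity
$1=\sum_m\chi(x/\bR'-m)$, where $\chi$ has compact support and $m$ runs over the integral
matrices in $V$. It splits $I=I[\bR,\Psi]$ into $O(|\bR|/|\bR'|)$ pieces $I_m$. Up to a
constant of modulus one, $I_m$ is a right translate of some $I[\bR',\Psi_m]$ by an element
$\mathbf n(x)$, and the $\Psi_m$ lie in a bounded family. Put
$$
\mathcal N=|\bR|^{-1/2}\|I\|_4,\qquad\mathcal N'=|\bR'|^{-1/2}\max_m\|I_m\|_4 .
$$
The triangle inequality gives
\begin{equation}\label{eq:badstep}
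\mathcal N\ll Z^{n(n+1)/4}\mathcal N'.
\end{equation}
We shall prove that
\begin{equation}\label{eq:goodstep}
\mathcal N\ll1+\mathcal N'\qquad\text{if no $R_j$ lies in the interval }(RZ^{-1/\theta},R).
\end{equation}

This implies the lemma. Indeed, repeat the passage from $\bR$ to $\bR'$ until the largest
entry is below the $\delta$-th power of the original $R_1$, and then use
\eqref{eq:bounded}. This takes $O_\delta(1)$ steps, so all families stay bounded. Each
step multiplies $\log R$ by $1-\delta$. Hence each of the original $R_j$ violates the
condition in \eqref{eq:goodstep} for only $O(1/\theta)$ steps, uniformly in $\delta$. At
those steps we use \eqref{eq:badstep}. The result is $\mathcal N\ll_\delta R_1^{O(\delta)}$,
and $\delta$ is arbitrarily small.

To prove \eqref{eq:goodstep} we may assume that $R$ is large. Let $R_1=\dots=R_l=R$ and
$R_j\le RZ^{-1/\theta}$ for $j>l$. Then $|\bR|/|\bR'|=Z^{l(l+1)/2}$, and the entries of $m$
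outside $m^{[l]}$ are bounded. Put $H=R^{1/4}$. For $\alpha_0,\beta_0$ in the unit ball of
$V_l$, set $\alpha=H\alpha_0/R$ and $\beta=H\beta_0/R^2$. Let
$\gamma=\mm(1+\alpha)\left(\begin{smallmatrix}1&0\\ \beta&1\end{smallmatrix}\right)$, so that
$$
\gamma z=(1+\alpha)z(1+\beta z)^{-1}(1+\alpha).
$$
If $z=x+iy$ with $x/\bR$ and $y$ bounded, then
\begin{equation}\label{eq:warp}
\gamma^{\pm1}z=z\pm(\alpha x+x\alpha-x\beta x)+O(R^{-1/2}),\qquad j(\gamma,z)=1+O(H/R).
\end{equation}
These estimates also hold for bounded complex $\alpha_0,\beta_0$. So the derivatives of
the error terms in $\alpha_0,\beta_0$ obey the same bounds. The $(p,q)$ entry of
$\alpha x+x\alpha-x\beta x$ is $O(H\bR_{pq}/R)$, which is $O(\bR'_{pq})$.

We have $(F|g\gamma^{-1})(\gamma z)=j(\gamma,z)^k(F|g)(z)$, and the Jacobian of
$z\mapsto\gamma z$ is $|j(\gamma,z)|^{-2n-2}$. Changing variables and using
\eqref{eq:warp}, we obtain
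\begin{multline*}
I_m(g\gamma^{-1})=\iint(F|g)(z)e^{-i\tr x}A_m(z;\alpha_0,\beta_0)\\
\times\exp\left(-iH\tr\Big(2\alpha_0\frac xR-\beta_0\frac{x^2}{R^2}\Big)\right)\dd x\,\dd y .
\end{multline*}
Here $A_m$ and all its derivatives in $\alpha_0,\beta_0$ are bounded. It vanishes unless
$x/\bR'=m+O(1)$ and $y$ lies in a fixed compact subset of $V^+$.

Let $w(\alpha_0,\beta_0)$ be a smooth probability density supported in the unit balls. By
invariance of the measure on $X$,
$$
\|I\|_4^4=\sum_{m_1,\dots,m_4}\int_X\iint w(\alpha_0,\beta_0)
\left(I_{m_1}I_{m_2}\overline{I_{m_3}I_{m_4}}\right)(g\gamma^{-1})
\,\dd\alpha_0\,\dd\beta_0\,\dd g .
$$
Insert the formula above with variables $z_1,\dots,z_4$, and put $\tilde x_j=x_j^{[l]}/R$.
Then $(x_j^2)^{[l]}/R^2=\tilde x_j^2+O(Z^{-2/\theta})$. The total phase is linear in
$(\alpha_0,\beta_0)$. If $\|Q(\tilde x_1,\dots,\tilde x_4)\|\ge Z^{-1/\theta}$, its
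gradient is $\gg HZ^{-1/\theta}\ge R^{1/8}$. When this holds throughout the support,
repeated integration by parts in $(\alpha_0,\beta_0)$ and \eqref{eq:bounded} show that the
quadruple contributes $O(R^{-B})$ for any $B$.

On the support we have $\tilde x_j=m_j^{[l]}/Z+O(1/Z)$. So Lemma \ref{lem:count} leaves
$O(Z^{l(l+1)})$ other quadruples. By H\"older's inequality on $X$, each contributes at
most $\max_m\|I_m\|_4^4$. Thus
$$
\|I\|_4^4\ll1+(|\bR|/|\bR'|)^2\max_m\|I_m\|_4^4,
$$
which is \eqref{eq:goodstep}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:L4}]
Take $R_j=\tau_j^{2/3}$ for $j\le r$ and $R_j=1$ for $j>r$, and put
$\xi_1=\diag(\xi,1)\in V^+$. Let $\chi$ be a smooth radial function on $V\otimes\C$ of
total mass one, supported close to $0$. The mean value property of $F|g$ gives
$$
F_\xi(g)=\iint(F|g)(x+iy)\Psi(x/\bR,y)e^{-i\tr\xi_1x}\,\dd x\,\dd y,
$$
where
$$
\Psi(x/\bR,y)=\int_{V_r}\psi(u)e^{i\tr\xi_1(x-u)}\chi(x-u+i(y-1))\,\dd u .
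$$
The substitution $u\mapsto x^{[r]}-u$ shows that these $\Psi$ form a bounded family. Write
$\xi_1=A^\top A$ with $A$ upper triangular. The map $x\mapsto AxA^\top$ and its inverse are
bounded in the coordinates $x/\bR$, because $\bR_{pq}$ is non-increasing in $p$ and $q$.
So the substitution $z\mapsto A^{-1}zA^{-\top}$ expresses $F_\xi$ as a right translate of
some $I[\bR,\Psi']$, with $\Psi'$ in a bounded family. Now apply Lemma
\ref{lem:L4general}. The proof for $G$ is the same.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:kernel}]
In the first two steps the implied constants do not depend on $\delta_0$ or $C_0$. Put
$\epsilon_0=C_0^{-1/3}$ and $\mathbf t=\diag(t_1,\dots,t_n)$.

\smallskip
\emph{Step 1: the size of the phase.}
Let $\Omega(C)$ be the set of pairs $(u,v)$ of complex symmetric $n\times n$ matrices with
$|u_{pq}|,|v_{pq}|\le CR_{pq}$. For such a pair we now write
$a=\tau^{-1/2}u\tau^{-1/2}$ and $b=\tau^{-1/2}v\tau^{-1/2}$. The entries of $a$ and $b$
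are at most $C\epsilon_0$. Put
$$
\ell_j(u,v)=\log d_j(W_h(a,b)),\qquad\varrho=\sum_jt_j\ell_j,
$$
and let $\varrho_2$ be the Taylor polynomial of $\varrho$ of degree two at the origin. We
claim that on $\Omega(C)$, if $C_0$ is large in terms of $C$,
\begin{equation}\label{eq:phase}
\ell_j\ll_C\epsilon_0,\qquad\varrho-\varrho_2\ll_C1,\qquad
\nabla_u\varrho,\ \nabla_v\varrho=\mathbf t\tau^{-1}+O(\delta_0)+O_C(\epsilon_0).
\end{equation}

First let $h=1$. We have $W=1+\sum_{l\ge1}(a^l+b^l)$, which gives the first bound. Expand
the Schur complement $d_j(W)$ in a geometric series, and then expand the logarithm. The
part of $\ell_j$ of degree $l$ is a linear combination of products
$x_{p_0p_1}x_{p_1p_2}\cdots x_{p_{l-1}p_l}$ with $p_0=p_l=j$, where each $x$ is $a$ or $b$.
The coefficients have total size $e^{O(l)}$. The linear part is $a_{jj}+b_{jj}$. After
multiplication by $\tau_j$, such a product becomes
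$$
\frac{y_{p_0p_1}y_{p_1p_2}\cdots y_{p_{l-1}p_l}}{\tau_{p_1}\cdots\tau_{p_{l-1}}},
$$
where each $y$ is $u$ or $v$.

Suppose that one factor is deleted from the numerator. Bound each remaining factor by
$C\tau_p^{2/3}$, where $p$ is its index on the side of the deleted factor. This uses each
of $p_1,\dots,p_{l-1}$ once and gives the bound $(C\epsilon_0)^{l-1}$. By \eqref{eq:tj},
the estimate for the gradients follows. If $l\ge3$, bound $y_{p_1p_2}$ by
$C(\tau_{p_1}\tau_{p_2})^{1/3}$ and the other factors as if $y_{p_1p_2}$ were deleted. This
gives $C^l\epsilon_0^{l-3}$, and hence the estimate for $\varrho-\varrho_2$.

For general $h$, the variables are replaced by $h_1uh_1^\top$ and $h_2vh_2^\top$, where
$h_1=\tau^{1/2}h\tau^{-1/2}$ and $h_2=\tau^{1/2}h^{-\top}\tau^{-1/2}$. The $(p,q)$ entries
of $h_1-1$ and $h_2-1$ are $O(\delta_0\min(1,\tau_p/\tau_q))$; for $h_2$ this follows from
the Neumann series. So this substitution is $1+O(\delta_0)$ and maps $\Omega(C)$ into
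$\Omega(2C)$. This proves \eqref{eq:phase}.

\smallskip
\emph{Step 2: locating the Fourier transform.}
On $V_r^2$ use the coordinates $y=(u_{pq}/R_{pq},v_{pq}/R_{pq})_{p\le q\le r}$. Define
$\zeta$ by $\zeta\cdot y=\tr(\xi u+\eta v)$, so that
$\dd\xi\,\dd\eta\asymp\mathcal V^{-2}\dd\zeta$. For $s=\rho+\nu$ we have
$p_s(-iW_h)=\exp\sum_js_j(\ell_j-i\pi/2)$. Hence
$$
|\mathcal K_{\nu,h}(\xi,\eta)|=e^{\pi(t_1+\dots+t_n)/2}\,\mathcal V^2\,|\widehat\phi(\zeta)|,
\qquad\phi(y)=\psi(u)\psi(v)e^{i\varrho_2(u,v)+\vartheta(u,v)}.
$$
The function $\vartheta$ is the sum of four terms:
\begin{itemize}
\item $i(\varrho-\varrho_2)(u,v)$;
\item $i\varrho(u+i,v+i)-i\varrho(u,v)$;
\item $\sum_j(\re s_j)\,\ell_j(u+i,v+i)$;
\item the value of $-k\log\det(1-ab)$ at $(u+i,v+i)$.
\end{itemize}
By \eqref{eq:phase}, each is holomorphic and $O(1)$ on $\Omega(2)$. Cauchy's estimate gives
$\nabla_y\vartheta\ll1$ on the support of $\phi$. Also $\|\phi\|_2\asymp1$.

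Rotate $y$ and $\zeta$ so that $\varrho_2=\sum_l(c_ly_l+\frac12q_ly_l^2)$, with real $c_l$
and $q_l$. Then $\|(\partial_l-ic_l)\phi\|_2\ll1+|q_l|$. By Plancherel's formula and
Chebyshev's inequality, at least half of the mass of $|\widehat\phi|^2$ lies in a box
$$
|\zeta_l-c_l|\le C(1+|q_l|)\quad\text{for all }l,
$$
where $C$ depends only on $n$ and $k$. It suffices to show that this box corresponds to a
subset of $\mathcal R$.

Each point of the box is $\nabla_y\varrho_2(y)+O(1)$ for some real $y\ll1$. By
\eqref{eq:phase} and Cauchy's estimate it is also $\nabla_y\varrho(y)+O(1)$. So there are
$u,v\in V_r$ with entries $O(R_{pq})$ such that
\begin{equation}\label{eq:close}
(\xi-\xi_0^{[r]})_{pq},\ (\eta-\eta_0^{[r]})_{pq}\ll R_{pq}^{-1},
\end{equation}
where $\xi_0=\nabla_u\varrho(u,v)$ and $\eta_0=\nabla_v\varrho(u,v)$ lie in $V$. Now fix
$\delta_0$ small and then $C_0$ large. By \eqref{eq:tj}, \eqref{eq:phase} and
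\eqref{eq:close}, the matrices $\xi,\eta,\xi_0^{[r]},\eta_0^{[r]}$ are all within $1/2$ of
the identity.

\smallskip
\emph{Step 3: an identity for the gradient.}
Let $h=1$. Write $W=U\Lambda U^\top$ with $U$ upper unitriangular and $\Lambda$ diagonal.
The diagonal part of $U^{-1}(\dd W)U^{-\top}$ is $\dd\Lambda$. Hence
$\dd\varrho=\tr(\Theta\,\dd W)$, where $\Theta=U^{-\top}\mathbf t\Lambda^{-1}U^{-1}$. The
matrix $\Theta$ is positive semidefinite, and $\Theta W$ is conjugate to $\mathbf t$. By
\eqref{eq:W},
$$
\nabla_a\varrho=(1-a)^{-1}\Theta(1-a)^{-1},\qquad
\nabla_b\varrho=(1-b)^{-1}\Theta(1-b)^{-1}.
$$
The product formula in \eqref{eq:W} and its transpose now give
$$
(\nabla_a\varrho)(1-ab)(\nabla_b\varrho)(1-ba)=(1-a)^{-1}(\Theta W)^2(1-a).
$$
So the left side has eigenvalues $t_j^2$. This remains true for general $h$, since the
substitution $(a,b)\mapsto(hah^\top,h^{-\top}bh^{-1})$ only conjugates the left side by
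$h^\top$. We have $\nabla_a\varrho=\tau^{1/2}\xi_0\tau^{1/2}$ and
$\nabla_b\varrho=\tau^{1/2}\eta_0\tau^{1/2}$. Therefore
$$
\sigma_j\left(\xi_0^{1/2}(\tau-u\tau^{-1}v)\eta_0^{1/2}\right)=t_j\qquad(1\le j\le n).
$$
The middle matrix is $\diag(M,C_0)$, where $M=(\tau-u\tau^{-1}v)^{[r]}$. Replacing $C_0$
by $0$ changes the singular values by $O(1)$. Write $\xi_0^{[r]}=A_0^\top A_0$ and
$\eta_0^{[r]}=B_0^\top B_0$, with upper triangular Cholesky factors. We obtain
\begin{equation}\label{eq:sv}
\sigma_j(A_0MB_0^\top)=t_j+O(1)=\tau_j+O(\tau_j^{1/3})\qquad(1\le j\le r).
\end{equation}

\smallskip
\emph{Step 4: perturbation.}
All matrices are now $r\times r$, and we write $\tau$ for $\tau^{[r]}$. Let $A$ and $B$ be
the Cholesky factors of $\xi$ and $\eta$. The matrix $M_0=A\tau B^\top$ has the same
singular values as $\xi^{1/2}\tau\eta^{1/2}$, and $\sigma_j(M_0)\asymp\tau_j$.

The $q$-th column of $A$ is a smooth function of $\xi^{[q]}$, and similarly for $B$. So
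\eqref{eq:close} shows that the $q$-th columns of $A-A_0$ and $B-B_0$ are
$O(\tau_q^{-2/3})$. Moreover,
$$
(u\tau^{-1}v)_{pq}\ll\sum_l\tau_l^{2/3}\,\tau_l^{-1}(\tau_l\tau_q)^{1/3}\ll\tau_q^{1/3}.
$$
Since $B$ and $B_0$ are upper triangular, it follows that the $q$-th column of
$E=A_0MB_0^\top-M_0$ is $O(\tau_q^{1/3})$.

Fix $j$ and write $E=E'+E''$, where $E'$ consists of the first $j$ columns. Then
$\|E''\|\ll\tau_j^{1/3}$. As $\tau B^{-\top}\tau^{-1}$ is bounded,
$$
E'M_0^{-1}=(E'\tau^{-1})(\tau B^{-\top}\tau^{-1})A^{-1}\ll\tau_j^{-2/3}.
$$
Thus $A_0MB_0^\top=(1+O(\tau_j^{-2/3}))M_0+O(\tau_j^{1/3})$. Together with \eqref{eq:sv},
this gives $\sigma_j(M_0)=\tau_j+O(\tau_j^{1/3})$. So $(\xi,\eta)\in\mathcal R$ if $C_1$
is large enough.
\end{proof}

\end{document}
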